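# Automorphisms of compact Kähler manifolds: Kummer rigidity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an automorphism of a compact Kähler manifold with simple action on cohomology. We prove that its measure of maximal entropy is singular with respect to Lebesgue measure, unless $f$ comes from an affine automorphism of a complex torus by a finite quotient and a modification.

**Résumé.** Soit $f$ un automorphisme d'une variété kählérienne compacte dont l'action en cohomologie est simple. Nous montrons que sa mesure d'entropie maximale est singulière, sauf si $f$ provient d'un automorphisme affine d'un tore par quotient fini et modification.

## 1. Introduction

### 1.1. Automorphisms and their measure of maximal entropy

Let $X$ be a connected compact Kähler manifold of dimension $n\ge2$, and let $f$ be an automorphism of $X$. The **dynamical degree** $d_j$ is the spectral radius of $f^*$ on $H^{j,j}(X;\mathbf R)$. One says that $f$ has **simple action on cohomology** if $f^*$ has a unique eigenvalue of maximal modulus on $H^*(X;\mathbf C)$, and this eigenvalue is simple. It then equals $d=d_p$ for a unique $p$, and the topological entropy of $f$ is $\log d$. On a surface, the condition just says that the entropy is positive.

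Such an automorphism has a unique measure of maximal entropy $\mu_f$. It is mixing, with $p$ positive and $q=n-p$ negative Lyapunov exponents [DS, dTD, dT]. Being ergodic, it is either singular or absolutely continuous with respect to Lebesgue measure. We determine when the second case occurs.

### 1.2. Examples

Let $F$ be an affine automorphism of a complex torus $T$ whose linear part has no eigenvalue of modulus $1$. Its action on cohomology is simple and $\mu_F$ is the Haar measure. Absolute continuity persists under equivariant finite quotients and modifications. This produces examples on Kummer surfaces, on generalized Kummer varieties, and on rational and Calabi–Yau threefolds [OT].

### 1.3. Main theorem

**Definition 1.1.** The pair $(X,f)$ is a **Kummer example** if there exist

- a complex torus $T$ and a finite group $G$ of affine automorphisms of $T$,
- an affine automorphism $F$ of $T$ that normalizes $G$,
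- a bimeromorphic morphism $X\to T/G$ that conjugates $f$ to the map induced by $F$.

**Main Theorem.** *Let $f$ be an automorphism of a compact Kähler manifold $X$ with simple action on cohomology. Then $\mu_f$ is absolutely continuous with respect to Lebesgue measure if and only if $(X,f)$ is a Kummer example.*

Cantat and Dupont proved this for projective surfaces [CD], and Filip and Tosatti for the remaining surfaces [FT]. Jang treated projective hyperkähler manifolds, under the stronger hypothesis that $\mu_f$ equals the canonical volume [Ja]. The analogous characterization of Lattès endomorphisms of $\mathbb P^k$ is due to Zdunik, and to Berteloot, Loeb and Dupont [Zd, BL, BD].

In all these cases, absolute continuity forces the positive Lyapunov exponents to be equal, and $\mu_f$ is a product of positive invariant $(1,1)$-currents. Neither property is available here. We make no assumption on the exponents, on their resonances, on the Jordan form of $f^*$, or on the canonical bundle.

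### 1.4. Applications

In the three corollaries, $f$ has simple action on cohomology. Exponents are counted with their complex multiplicities.

**Corollary 1.2.** *The following properties are equivalent.*

1. *$\mu_f$ is absolutely continuous.*
2. *The positive exponents of $\mu_f$ add up to $\frac12\log d$, and the negative ones to $-\frac12\log d$.*
3. *The local dimension of $\mu_f$ is $2n$ almost everywhere.*
4. *$(X,f)$ is a Kummer example.*

**Corollary 1.3.** *Assume that $K_X$ is torsion. The metric entropy of the canonical volume is strictly smaller than the topological entropy, unless $(X,f)$ is a Kummer example.*

**Corollary 1.4.** *If the algebraic integer $d_1$ has degree larger than $n(2n-1)$, then $\mu_f$ is singular.*

### 1.5. Related problems

Corollary 1.3 is a holomorphic counterpart of Katok's entropy conjecture for geodesic flows [Ka], a proof of which has been announced in [OA]. The regularity of stable foliations, which takes up Section 6, is also central to Ghys' conjecture on holomorphic Anosov diffeomorphisms; see [Zh].

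### 1.6. Organization of the paper

Section 2 contains preliminaries. Section 3 is the key step: we solve the Monge–Ampère equation in a degenerating sequence of Kähler classes, and obtain in the limit parallel metrics along unstable manifolds. Yau's theorem was introduced in this subject by Filip and Tosatti, who use the equality case of Jensen's inequality in a fixed class. We use instead the Aubin–Yau inequality in classes of very large volume.

Section 4 shows that unstable manifolds are flat. Sections 5 and 6 follow the broad scheme of [CD]: normal families, holomorphic foliations, Hartogs extension. The arguments are different, and use ideas of Journé [Jo] and of Benson and Gordon [BG]. The corollaries are proved in Section 7, and a regularity lemma in the appendix.

## 2. Invariant currents and unstable manifolds

Fix a Kähler form $\omega$ with $\int\omega^n=1$, and put $\omega_k=(f^k)^*\omega$. We identify real $(1,1)$-forms with Hermitian forms, and normalize $dd^c$ so that $dd^c|z|^2$ is the standard one.

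**Until the end of Section 6, we assume that $\mu=\mu_f=h\,\omega^n$ is absolutely continuous.** Every statement on unstable manifolds has a stable counterpart, obtained from $f^{-1}$.

### 2.1. Lyapunov exponents

Let $\chi_1>\dots>\chi_r>0>\chi_{r+1}>\dots>\chi_s$ be the distinct exponents, and let $E_l$ be the Oseledets spaces, of complex dimensions $m_l$. Put $\lambda_l=e^{2\chi_l}$ and $E_{[i,j]}=E_i\oplus\dots\oplus E_j$. Pesin's formula reads
$$\prod_{l\le r}\lambda_l^{m_l}=d.\tag{2.1}$$
Let $H_\lambda\subset H^{1,1}(X;\mathbf R)$ be the real part of the sum of the generalized eigenspaces of $f^*$ whose eigenvalues have modulus $\lambda$. Put $H_{>\lambda}=\bigoplus_{\lambda'>\lambda}H_{\lambda'}$.

**Lemma 2.1.** *Consider a tensor product of bundles $E_l$, of spaces $H_\lambda$, and of their duals and conjugates. If its Lyapunov exponent is not zero, every measurable invariant section vanishes almost everywhere.*

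Indeed, the norm of a non-zero section would tend to $0$ or $\infty$ along orbits, against Poincaré recurrence. For instance, an equivariant linear map $H_\lambda\to E_a^*\otimes\bar E_b^*$ vanishes unless $\lambda=e^{\chi_a+\chi_b}$.

### 2.2. Invariant currents

Choose smooth representatives $\tilde\alpha$ of the classes $\alpha\in H^{1,1}(X;\mathbf R)$, linearly in $\alpha$. Write $f^*\tilde\alpha=\widetilde{f^*\alpha}+dd^c\psi_\alpha$, with $\psi_\alpha$ linear in $\alpha$. By iteration,
$$(f^k)^*\tilde\alpha=\widetilde{(f^k)^*\alpha}+dd^c\psi,\qquad \|\psi\|_\infty\lesssim\sum_{i<k}\|(f^i)^*\alpha\|.\tag{2.2}$$
For $\alpha\in H_{>1}$, put
$$S_\alpha=\tilde\alpha+dd^cv_\alpha,\qquad v_\alpha=\sum_{k\ge1}\psi_{(f^{-k})^*\alpha}\circ f^{k-1}.$$
The function $v_\alpha$ is continuous, and $f^*S_\alpha=S_{f^*\alpha}$. The current $S_\alpha$ need not be positive. It vanishes on stable manifolds, because $S_\alpha=(f^k)^*S_{(f^{-k})^*\alpha}$ has arbitrarily small potentials on any local stable manifold. For $\alpha\in H_\lambda$ with $\lambda<1$, define $S_\alpha$ in the same way with $f^{-1}$.

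### 2.3. Normal forms

We use the normal forms of [KS, Theorem 2.5]. Their construction, carried out with holomorphic jets, gives holomorphic charts (compare [JV]).

For almost every $x$ there is a biholomorphism $\xi_x\colon E_{[1,r]}(x)\to W^u(x)$ tangent to the identity, measurable and tempered in $x$. Write $z=(z_1,\dots,z_r)$ and give $z_l$ the weight $\chi_l$. Then $\xi_{fx}^{-1}f\xi_x$ and $\xi_y^{-1}\xi_x$, for $y\in W^u(x)$, are polynomial, and their $l$-th component has weighted degree at most $\chi_l$.

The subspaces on which $z_{l+1},\dots,z_r$ are constant are therefore well defined, and tangent to $E_{[1,l]}$. We call them **$l$-leaves**. Changes of charts act on $E_{[1,l]}/E_{[1,l-1]}\simeq E_l$ by constant matrices, so these bundles carry $f$-invariant flat connections. **Parallel** will mean parallel along almost every unstable manifold.

Since $f$ has constant Jacobian in these charts, the conditional measures of $\mu$ are Lebesgue measures [LY, I, Corollary 6.1.4]. Since $\mu$ is mixing, it is Bernoulli [Le]. Hence a measurable function that is constant on unstable manifolds is almost everywhere constant [LY, I, Theorem B].

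Fix a **Pesin box** $\mathcal B$. This is a disjoint union of pieces $\xi_t(B)$, where $B\subset\mathbf C^p$ is a fixed ball, the charts $\xi_t$ have uniform bounds, and $f^{-k}$ contracts the pieces at a uniform exponential rate. The restriction of $\mu$ to $\mathcal B$ is $\int(\xi_t)_*\mathrm{Leb}\,d\nu(t)\ne0$. For a smaller concentric ball $B'$, denote by $\mathcal B'$ the corresponding box. By recurrence, every compact subset of almost every unstable manifold lies in some $f^k\xi_t(B')$ with $k\ge0$.

Put $|z|_*=\max|z_l|^{1/\chi_l}$. A function has **order at most $\sigma$** if it is $O((1+|z|_*)^{\sigma+\varepsilon})$ for all $\varepsilon>0$.

**Lemma 2.2.** *Let $\alpha\in H_\lambda$ and $\sigma=\max(\log\lambda,0)$. On almost every unstable manifold, $\tilde\alpha$ has a potential of order at most $\sigma$. So has $S_\alpha$ if $\lambda>1$.*

*Proof.* Fix a small $\varepsilon$. The image of $B_k=\{|z|_*\le e^{(1-\varepsilon)k}\}$ under $f^{-k}\xi_x$ has diameter tending to $0$. By (2.2), $\tilde\alpha$ has a potential $u_k=O(e^{(\sigma+\varepsilon)k})$ on $B_k$. Let $P_k$ be the Taylor polynomial of weighted degree $\le\sigma$ of the pluriharmonic function $u_{k+1}-u_k$. By Cauchy's estimates, $u_k-\sum_{i<k}P_i$ converges to a potential of order at most $\sigma+O(\varepsilon)$. Two such potentials differ by a polynomial of weighted degree $\le\sigma$, so the order is at most $\sigma$. ∎

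## 3. Degenerating Calabi–Yau metrics

Fix $l\le r$ and put $m=1+m_1+\dots+m_{l-1}$. The bundle $D_l=\det E_{[1,l-1]}\otimes E_l$ is the top Oseledets space of $\Lambda^mTX$, and it has a flat connection along unstable manifolds. We encode a metric on $D_l$ by the tensor $\sum e\otimes\bar e$, the sum being over an orthonormal basis.

**Theorem 3.1.** *There is a measurable parallel metric $\Gamma_l$ on $D_l$ such that*
$$\sup_{k\ge0}\int\big\langle(\omega+\omega_{-k})^m,\Gamma_l\big\rangle\,d\mu<\infty.$$

We shall use twice the theorem of Komlós [Ko]: a bounded sequence in $L^1$ has a subsequence whose Cesàro means converge almost everywhere to an integrable function.

### 3.1. The unstable Jacobian

Put $J_N=|\det Df^N|_{E_{[1,r]}}|^2$.

**Lemma 3.2.** *For every $\delta>0$ there is $K$ such that $\mu\{J_N<d^N/K\}<\delta$ for all $N$.*

*Proof.* It suffices to show that $\log(J_1/d)$ is a measurable coboundary. This function is bounded, and has zero mean by (2.1).

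We have $J_N\,\omega^n\lesssim\omega_N^p\wedge\omega^q$, and the integral of the right-hand side is $O(d^N)$ because the action on cohomology is simple. Choose a set $A=\{h\le C\}$ of positive measure. Then $\int_AJ_Nd^{-N}d\mu\lesssim1$.

Let $f_A$ be the first return map, $t_k$ the $k$-th return time, and $\varphi_k=\log(J_{t_k}d^{-t_k})$. Summing the last bound against the weights $L^{-1}(1+N/L)^{-2}$ gives
$$\frac1L\sum_{k\le L}\int_A\exp\big(\varphi_k-2\log(1+t_k/L)\big)\,d\mu\lesssim1.$$
As $\int_At_k\,d\mu=k$, the averages $\frac1L\sum_{k\le L}\int_A\varphi_k^+d\mu$ are bounded. As $\int_A\varphi_k\,d\mu=0$, the functions $\psi_L=\frac1L\sum_{k\le L}\varphi_k$ are bounded in $L^1(A)$. By Birkhoff's theorem, $\psi_L-\psi_L\circ f_A\to\varphi_1$ almost everywhere. Komlós' theorem gives $\psi$ with $\varphi_1=\psi-\psi\circ f_A$, which extends to a solution of the cohomological equation on $X$. ∎

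### 3.2. A Monge–Ampère equation

Choose $\rho>1$ close to $1$, so that:

- $\rho<\lambda_r$, and $d_j\rho^{p-j}<d$ for $j<p$;
- $f^{-N}$ contracts the pieces of $\mathcal B$ faster than $\rho^{-N/2}$;
- $H_\rho=0$.

Put $\eta=\omega_N+\rho^N\omega$. Expanding $\eta^n$ gives $c_N:=\int\eta^n\lesssim d^N\rho^{qN}$. By Yau's theorem [Ya], there is a Kähler form $\Omega=\Omega_N$ with
$$[\Omega]=[\eta],\qquad\Omega^n=c_N\,\omega^n.$$
The following integrals are cohomological:
$$\int(\operatorname{tr}_\Omega\eta)\,\omega^n=n,\qquad\int(\operatorname{tr}_\Omega\omega)\,\omega^n\le n\rho^{-N},\qquad\int(\operatorname{tr}_\eta\Omega)\,\eta^n=nc_N.\tag{3.1}$$

Split $[\omega]=\beta+\gamma$ according to whether the eigenvalues have modulus larger or smaller than $\rho$. For $0\le k\le N$, the class $[\omega_{N-k}]$ is represented by $(f^N)^*\widetilde{(f^{-k})^*\beta}+\widetilde{(f^{N-k})^*\gamma}$. This form is bounded by a fixed multiple of $\eta$. Monotonicity of intersections of nef classes gives
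$$\int(\omega_N+\omega_{N-k})^m\wedge\Omega^{n-m}\lesssim c_N.\tag{3.2}$$

We also have $\eta^n\gtrsim J_N\rho^{qN}\omega^n$. The first identity in (3.1) bounds $\Omega$ from below in probability, and Lemma 3.2 bounds $\Omega^n/\eta^n$ from above. Thus, for every $\delta$, there is $K$ independent of $N$ such that
$$K^{-1}\eta\le\Omega\le K\eta\quad\text{outside a set of $\mu$-measure }\delta.\tag{3.3}$$

### 3.3. The Bochner estimate

Let $G$ be the logarithm of the trace of $\Lambda^m\Omega$ with respect to $\Lambda^m\omega$. Let $\tilde G$ be its truncation to $[-C_0N,C_0N]$. We take $C_0$ so large that $\tilde G=G$ wherever (3.3) holds, for $N$ large. For a constant $m$-vector $v\ne0$ in a coordinate chart, put $w=e^{-G}|v|^2_\Omega$. This function is bounded independently of $N$.

**Lemma 3.3.** *On compact subsets of the chart, $\int\big(|\nabla\tilde G|_\Omega^2+|\nabla w|_\Omega^2\big)\omega^n\lesssim N\rho^{-N}$.*

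*Proof.* Let $\Delta$ be the Laplacian of $\Omega$. It is symmetric with respect to $\omega^n$. Since $\mathrm{Ric}(\Omega)=\mathrm{Ric}(\omega)$, the $\Omega$-traces of the curvatures of $(TX,\Omega)$ and $(TX,\omega)$ are $O(\operatorname{tr}_\Omega\omega)$. Apply Bochner's inequality to the identity map of $\Lambda^mTX$, from one metric to the other, and to $v$:
$$\Delta G\ge-C\operatorname{tr}_\Omega\omega,\qquad\Delta\log|v|_\Omega^2\ge-C\operatorname{tr}_\Omega\omega.$$
As $\int\Delta G\,\omega^n=0$, (3.1) gives $\int|\Delta G|\,\omega^n\lesssim\rho^{-N}$. Multiplying $\Delta G$ by $\tilde G$ and integrating gives the first bound.

Next, $\Delta w\ge w\,\Delta\log w\ge-C(\operatorname{tr}_\Omega\omega+|\Delta G|)$. Multiply by $\vartheta^2w$, where $\vartheta$ is a cut-off function, and integrate by parts. Since $|\nabla\vartheta|_\Omega^2\lesssim\operatorname{tr}_\Omega\omega$, the second bound follows. ∎

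### 3.4. Proof of Theorem 3.1

Define $\Gamma^N$ at $f^Nx$ to be $h(x)^{-1}$ times the image under $Df^N$ of the tensor of $\Omega|_{D_l(x)}$. By (3.2),
$$\int\big\langle(\omega+\omega_{-k})^m,\Gamma^N\big\rangle\,d\mu\lesssim1\qquad(0\le k\le N).\tag{3.4}$$
By (3.3) and $\rho<\lambda_r$, the tensor $\Gamma^N$ is bounded below outside a set of measure $\delta$, uniformly for large $N$.

Fix $k$. *We claim that the ratio between $\Gamma^N(y')$ and the parallel transport of $\Gamma^N(y)$ tends to $1$ in probability, for pairs $(y,y')$ in the same piece of $f^k\mathcal B$.*

Consider the exponentially small pieces $P_t=f^{k-N}\xi_t(B)$. Discarding a set of $t$ of measure $O(\delta)$, we may assume that $P_t$ contains a point where the normal chart has uniform bounds, $h\le K$ and $J_N\ge d^N/K$. Then $J_N\gtrsim d^N$ on all of $P_t$, since $f^N$ has constant Jacobian in normal charts.

The relation $(h\circ f)\operatorname{Jac}f=h$ and Lusin's theorem give, for almost every pair in an unstable manifold,
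$$h(x')/h(x)=\prod_{i\ge1}\operatorname{Jac}f(f^{-i}x)/\operatorname{Jac}f(f^{-i}x').$$
So $h(x')/h(x)\to1$ uniformly for pairs in $P_t$, and $h\lesssim1$ on $P_t$.

On the union of these pieces, $\mu\lesssim\omega^n\lesssim\eta^n/c_N$. The coordinate vector fields of $B$, transported to $P_t$, have bounded $\eta$-norm. By the last identity in (3.1), their $\Omega$-norms are bounded in $L^2(\mu)$. Cauchy–Schwarz and Lemma 3.3 now show that the gradients of $\tilde G$ and $w$, read in $B$, have norm $O(N^{1/2}\rho^{-N/2})$ in $L^1(\mathrm{Leb}\otimes\nu)$.

Apply Poincaré's inequality on $B$, with finitely many charts and enough vectors $v$ to determine a Hermitian form. Outside a set of pairs $(x,x')\in P_t^2$ of measure $O(\delta)+o(1)$, the matrices of $\Lambda^m\Omega$ satisfy
$$\|\Lambda^m\Omega(x')-\Lambda^m\Omega(x)\|\le\rho^{-N/4}\|\Lambda^m\Omega(x)\|.$$
The parallel transport from $D_l(x)$ to $D_l(x')$ is exponentially close to the identity. Moreover, for every $\varepsilon>0$, (3.3) and Oseledets' theorem show that $\Lambda^m\Omega\ge e^{-\varepsilon N}\|\Lambda^m\Omega\|$ on $D_l$, with probability tending to $1$. The claim follows.

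By Borel–Cantelli, the convergence holds almost surely along a subsequence, for all $k$. By Komlós' theorem, Cesàro means of a further subsequence converge almost everywhere to a tensor $\Gamma_l$, which is therefore parallel. The lower bound on $\Gamma^N$ and Fatou's lemma show that $\Gamma_l$ is positive definite. Fatou's lemma and (3.4) give the estimate. ∎

## 4. Linearization along unstable manifolds

Let $\alpha_l$ be the component of $[\omega]$ in $H_{\lambda_l}$, and put $S_l=S_{\alpha_l}$.

**Theorem 4.1.** *There are parallel metrics $Q_l$ on $E_l$, for $l\le r$, such that $\int\operatorname{tr}_{Q_l}(\omega|_{E_l})\,d\mu<\infty$. Almost every unstable manifold is parametrized by $\mathbf C^p$, with coordinates $\zeta=(\zeta_1,\dots,\zeta_r)$ in which the $E_l$ are almost everywhere the coordinate subspaces, $Q_l=|d\zeta_l|^2$, and $f$ is affine. If $u_l$ is a potential of $S_l$ on this manifold, then:*

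1. *$\partial_{\zeta_l}u_l-\bar\zeta_l$ is holomorphic;*
2. *$u_l-|\zeta_l|^2$ is pluriharmonic on the subspaces where $\zeta_1,\dots,\zeta_{l-1}$ are constant;*
3. *on these subspaces, each $S_\alpha$ with $\alpha\in H_{\lambda_l}$ is a constant form, of norm independent of the manifold.*

We call such a parametrization **flat**.

### 4.1. Frames

The tensors $\Gamma_1,\dots,\Gamma_r$ determine inductively parallel metrics $g_l$ on $E_l$, such that $\Gamma_l$ corresponds to $\det g_1\otimes\dots\otimes\det g_{l-1}\otimes g_l$. Put $g=\bigoplus g_l$.

All the metrics $(f^k)^*g$, $k\in\mathbf Z$, are parallel. By §2.3, their sequence is almost everywhere isomorphic to a fixed sequence $(\gamma_k)$ of metrics on the graded space $\bigoplus\mathbf C^{m_l}$. Let $\hat X$ be the bundle of these isomorphisms. Its structure group is compact, so it carries a natural probability measure.

Choose a graded linear map $A$ with $A^*\gamma_k=\gamma_{k+1}$ for all $k$. Then $\hat f(e)=Df\circ e\circ A^{-1}$ is a measure-preserving transformation of $\hat X$. By recurrence, the eigenvalues of $A$ on $\mathbf C^{m_l}$ have modulus $e^{\chi_l}$.

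**Lemma 4.2.** *Every measurable equivariant linear map $H_\lambda\to E_a^*\otimes\bar E_b^*$, with $a,b\le r$, is parallel.*

*Proof.* In frames, it is a vector-valued function $\hat T$ on $\hat X$ with $\hat T\circ\hat f=R\hat T$, for a fixed matrix $R$. By recurrence, its values lie in the span of the eigenvectors of $R$ with eigenvalues of modulus $1$. On this span, $R$ preserves a norm. If $e'$ is the parallel transport of $e$, the norm of $\hat T(\hat f^{-k}e')-\hat T(\hat f^{-k}e)$ is therefore independent of $k$. By Lusin's theorem, it tends to $0$ along a subsequence. ∎

We shall prove the following property by induction on $l$.

**$(L_l)$** *On almost every $l$-leaf there are coordinates $w_j=z_j+A_j(z_{j+1},\dots,z_l)$, $j\le l$, where $A_j$ is a polynomial of weighted degree $\le\chi_j$, in which the $E_j$ are almost everywhere the coordinate subspaces. Moreover, $\operatorname{tr}_{g_j}(\omega|_{E_j})\in L^1(\mu)$ for $j\le l$.*

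### 4.2. The invariant currents along the leaves

**Lemma 4.3.** *Assume $(L_l)$. Let $\alpha\in H_\lambda$ with $\lambda\ge\lambda_l$, and let $a\le l$. On the $l$-leaves, the component of $S_\alpha$ on $E_l\times E_a$ is a parallel tensor. It vanishes unless $\lambda=e^{\chi_l+\chi_a}$. The component $Q_l$ of $S_l$ on $E_l\times E_l$ is positive definite.*

*Proof.* Translations in the coordinates $w$, with parallel transport of frames, give a measure-preserving action on $\hat X$, normalized by $\hat f$. The coefficients of smooth $(1,1)$-forms along the $l$-leaves are integrable functions on $\hat X$.

For any class $\alpha$ and frame vectors $Y\in E_l$, $Z\in E_a$, let $T_\alpha(Y,\bar Z)$ be the conditional expectation of $\tilde\alpha(Y,\bar Z)$ with respect to the sets invariant under translations along $E_l$. A term $Y\bar Zv$, with $v$ bounded, has zero average along $E_l$ after mollification. Hence $T_{f^*\alpha}=f^*T_\alpha$. By Lemmas 2.1 and 4.2, $T_\alpha$ is parallel and satisfies the stated vanishing. In particular $T_{\alpha_l}=T_{[\omega]}>0$ on $E_l$. It remains to show that $S_\alpha=T_\alpha$ when $\lambda\ge\lambda_l$.

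Suppose $a=l$. Fix a test function $\vartheta$ on $\mathbf C^{m_l}$. Let $\mathcal D_k(e)$ be the pairing of $S_\alpha-T_\alpha$ with $|\det A|^{-2k}\vartheta\circ A^{-k}$ along the $E_l$-orbit of $e$, where $A$ is restricted to $\mathbf C^{m_l}$. We view it as a linear function of $\alpha\in H_\lambda$. By the mean ergodic theorem, $\mathcal D_k\to0$ in $L^1$. By equivariance, $\mathcal D_k\circ\hat f^k=R^k\mathcal D_0$, where the eigenvalues of the matrix $R$ have modulus $\lambda/\lambda_l\ge1$. Hence $\mathcal D_0=0$.

Suppose $a<l$. For $Y'\in E_l$, we have $\bar Y'S_\alpha(Y,\bar Z)=\bar ZS_\alpha(Y,\bar Y')=0$. After mollification, $S_\alpha(Y,\bar Z)$ is thus an integrable function on $\hat X$ that is holomorphic along $E_l$. It equals its averages over large balls of $E_l$, hence its conditional expectation. ∎

### 4.3. Controlled currents

Assume $(L_j)$ for $j<l$, and work on the $l$-leaves. The map $\tau=z_l$ fibers them by $(l-1)$-leaves, which we call **fibers**. Let $\mathrm{vol}$ be the volume form of $g_1,\dots,g_l$.

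For a measurable family $\sigma$ of positive measures on the $l$-leaves, put $I_k(\sigma,B')=\int_{f^k\mathcal B'}(\sigma/\mathrm{vol})\,d\mu$. If $\sigma$ is singular, this means that we replace $\mathrm{vol}$ by $\sigma$ in the conditional measures of $\mu$ on the $l$-leaves of the box.

A measurable family $\Theta$ of closed positive currents of bidimension $(a,a)$ is **controlled** if, for all $B'\Subset B$,
$$\sup_{k\ge0}I_k\big(\Theta\wedge(\omega+\omega_{-k})^a,B'\big)<\infty.$$
Theorem 3.1 shows that $\Theta_1=(\tau^*g_l)^{m_l-1}$ is controlled. A closed positive current bounded by a controlled one is controlled.

**Lemma 4.4.** *If $\Theta$ is controlled, $\alpha\in H_{>1}$ and $S_\alpha\wedge\Theta\ge0$, then $S_\alpha\wedge\Theta$ is controlled.*

*Proof.* This is the Chern–Levine–Nirenberg argument. Put $\beta=\omega+\omega_{-k}$. Let $\vartheta$ be a cut-off function on $B$, transported by $f^k\xi_t$, so that $\pm dd^c\vartheta\lesssim\omega_{-k}$. Then
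$$\int\vartheta\,S_\alpha\wedge\Theta\wedge\beta^{a-1}=\int(\vartheta\tilde\alpha+v_\alpha\,dd^c\vartheta)\wedge\Theta\wedge\beta^{a-1}\lesssim\int_{\operatorname{supp}\vartheta}\Theta\wedge\beta^a.\qquad∎$$

We now construct $w_1,\dots,w_{l-1}$ successively on the $l$-leaves. Suppose that $w_1,\dots,w_{j-1}$ are constructed, with $dw_i=0$ almost everywhere on $E_b$ for $b\ne i$. Call their common level sets **$j$-slices**. Let $\Theta_j$ be the product of $\Theta_1$ with the volume form of $(w_1,\dots,w_{j-1})$.

Once $w_j$ is available, a parallel subspace $F\subset E_j$ defines **$F$-slices**, the level sets of $(w_1,\dots,w_{j-1},w_j\bmod F)$. It defines likewise a current $\Theta_F$. For $F=E_j$ these are the $j$-slices and $\Theta_j$, and $w_j$ is not needed.

**Lemma 4.5.** *Let $j<l$ and $\theta\in H_{>\lambda_l}$. Let $S'$ be the restriction of $S_\theta$ to the $i$-slices, where either $i=j$ and $F=E_j$, or $i=j+1$ and $S'$ is independent of $w_j$. Assume that $S'$ is positive, that it vanishes on the fibers, and that $S'\wedge\Theta_F$ is controlled. Then $S'=0$.*

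*Proof.* By positivity, $S'$ is on each slice the pull-back of a current by $\tau$. So $S'\wedge\Theta_F$ is an integral of currents of integration on the intersections $N$ of the fibers with the $F$-slices.

Multiply it $\dim F$ times by $S_j$, then $m_{j+1}$ times by $S_{j+1}$, and so on up to $S_{l-1}$. By Lemma 4.3, on almost every $N$ all the successive products are positive, and the last one is a fixed multiple of the volume form. The potentials being continuous, this extends by continuity, product after product, to every $N$.

Let $\sigma_\theta$ be the product of the volume form of the fibers with $S'\wedge\Theta_1$. Lemma 4.4 shows that $I_k(\sigma_\theta,B')$ is bounded. Pulling back by $f^k$, we get for every $\varepsilon>0$
$$I_0(\sigma_{(f^k)^*\theta},B')\lesssim\lambda_l^ke^{\varepsilon k}.$$
On almost every leaf of the box, the integral of a test function against $\sigma_{(f^k)^*\theta}$ is therefore $O(\lambda_l^ke^{2\varepsilon k})$. But it is a linear combination of sequences $k^a\kappa^k$ with $|\kappa|>\lambda_l$. So it vanishes, and $S'=0$ on every $f^k\mathcal B'$. ∎

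### 4.4. Proof of Theorem 4.1

Let $j<l$, and assume that $w_1,\dots,w_{j-1}$ are constructed and $\Theta_j$ is controlled. We construct $w_j$ and show that $\Theta_{j+1}$ is controlled.

• *Limit classes.* Let $F\ne0$. Let $H^0\subset H_{>1}$ be the space of classes whose currents vanish on the $F$-slices of almost every leaf. Let $\beta_k$ be the component of $[\omega_k]$ in $H_{>1}$, and $n_k$ its norm modulo $H^0$.

The average of $S_{\beta_k}$ along $E_j$ is $(f^k)^*Q_j$. Hence $n_k\gtrsim\lambda_j^ke^{-\varepsilon k}$. By (2.2), $\omega_k-S_{\beta_k}$ has local potentials of polynomial size in $k$. So every limit $\theta$ of $\beta_k/n_k$ modulo $H^0$ gives a current $S_\theta$ that is positive and non-zero on the $F$-slices.

• *Large eigenvalues.* The components of the $\beta_k$ in $H_{>\lambda_j}$ vanish on the $j$-slices. Otherwise, with $F=E_j$, we could choose the limit $\theta$ in $H_{>\lambda_j}$. By Lemma 4.3, $S_\theta$ would vanish on the intersections of the fibers with the $j$-slices. This contradicts Lemmas 4.4 and 4.5.

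• *Construction of $w_j$.* Use the coordinates $w'=(w_1,\dots,w_{j-1})$, $z_j$ and $z''=(z_{j+1},\dots,z_l)$. In them, $E_j$ is the direction of $z_j$. Let $V$ be the span of the classes $(f^k)^*\alpha_j$. For $\alpha\in V$, Lemmas 2.2 and 4.3 give a potential
$$u_\alpha=Q_\alpha(z_j)+\operatorname{Re}\big(P_\alpha(z_j)+L_\alpha(z_j)\big)+K_\alpha.$$
Here $Q_\alpha$ is a parallel Hermitian form, $P_\alpha$ is quadratic and $L_\alpha$ is linear in $z_j$. The function $K_\alpha$ and the coefficients of $P_\alpha$ and $L_\alpha$ are continuous in $(w',z'')$. The latter have orders at most $0$ and $\chi_j$, respectively.

Write $P_k$ and $L_k$ when $\alpha=(f^k)^*\alpha_j$. On the $j$-slices, the positive form $\omega_k$ has the potential $u_\alpha+R_k$. By the previous step and Lemma 2.2, $|R_k|\lesssim\lambda'^k(1+|z_j|)^2$ for bounded $(w',z'')$, with $\lambda'<\lambda_j$.

Let $\ell$ be the pairing with $dd^c$ of a positive test form in $z''$. Then $\ell(u_\alpha+R_k)\ge0$ for all $z_j$. Letting $z_j$ run over the sphere of radius $t\ge1$, we obtain
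$$t^2|\ell P_k|+t|\ell L_k|\lesssim k^C\lambda_j^k+t^2\lambda'^k.$$
With $t=e^{\varepsilon k}$ and $\varepsilon$ small, $\ell P_k$ and $\ell L_k$ are exponentially smaller than $\lambda_j^k$. As $V\subset H_{\lambda_j}$, they vanish. So $P_\alpha$ and $L_\alpha$ are pluriharmonic in $z''$ for all $\alpha\in V$.

They are holomorphic in $w'$, because Lemma 4.3 gives $S_\alpha(E_j,\bar E_a)=0$ for $a<j$. In view of their orders, they do not depend on $w'$, $P_\alpha$ is constant, and $L_\alpha$ is a polynomial of weighted degree $\le\chi_j$.

Thus, for $Y\in E_j$, the current $\iota_YS_\alpha=\bar\partial(Yu_\alpha)$ is a smooth form. For $\alpha=\alpha_j$ it equals $Q_j(Y,\overline{dw_j})$, with $w_j=z_j+A_j(z'')$ as required. By Lemma 2.1, $\iota_YS_\alpha$ vanishes almost everywhere on $E_b$ for $b\ne j$. So does $dw_j$, and on the $j$-slices
$$S_\alpha=Q_\alpha(dw_j)+S'_\alpha\qquad(\alpha\in V),$$
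where $S'_\alpha$ is a current in the variables $z''$.

• *Control of $\Theta_{j+1}$.* Start with $F=E_j$, and take a limit class $\theta$ for the $F$-slices. We may choose it in $V$. Both $Q_\theta|_F$ and $S'_\theta$ are positive. The current $S'_\theta\wedge\Theta_F\le S_\theta\wedge\Theta_F$ is controlled, and $S'_\theta$ vanishes on the fibers by Lemma 4.3. Hence $S'_\theta=0$ by Lemma 4.5, and $Q_\theta|_F\ne0$.

Multiplying $\Theta_F$ repeatedly by $S_\theta$, we see that $\Theta_{F'}$ is controlled, where $F'\subsetneq F$ is the kernel of $Q_\theta|_F$. After finitely many steps we reach $F=0$, that is, $\Theta_{j+1}$.

• *Conclusion.* Put $w_l=z_l$. Since $\Theta_l$ is controlled, the integrals of $\operatorname{tr}_{g_l}(\omega|_{E_l})$ over $f^k\mathcal B'$ are bounded. By mixing, this function is integrable. This proves $(L_l)$.

Property $(L_r)$ gives the flat parametrizations, and assertions (1)–(3) follow from Lemma 4.3 at all levels. The norm of a parallel tensor with respect to a parallel metric is constant by §2.3. In particular $Q_l$ and $g_l$ are comparable. ∎

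From now on, $Q_l$ is defined for all $l\le s$, and extended by zero on the other Oseledets spaces. **Typical** stable and unstable manifolds are those which satisfy Theorem 4.1 and lie in the support of $\mu$.

## 5. Normal families of plaques

### 5.1. Rescaling

Choose a point $x_0$ of the support whose orbit returns, at times $N_i\to\infty$ and $-N_i'\to-\infty$, to a Pesin set on which flat parametrizations have uniform bounds. By the graph transform [BP], the points that follow this orbit in Pesin charts from time $-N'_i$ to time $N_i$ are parametrized holomorphically by their unstable coordinate at time $N_i$ and their stable coordinate at time $-N_i'$.

This gives open embeddings $\Psi_i\colon\mathbb D\to X$, with $\Psi_i(0)=x_0$, where $\mathbb D$ is a fixed product of balls with coordinates $y=(y_1,\dots,y_s)$. After extraction, $f^{N_i}\Psi_i$ converges uniformly to a limit of flat unstable parametrizations in $(y_1,\dots,y_r)$. Likewise, $f^{-N'_i}\Psi_i$ converges to a limit of flat stable parametrizations in the other variables.

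Let $u_a^i$ be a local potential of $S_a$, composed with $f^{N_i}\Psi_i$ if $a\le r$ and with $f^{-N'_i}\Psi_i$ if $a>r$. These functions converge uniformly to functions $u_a$. For $a\le r$, the limit $u_a$ depends only on $y_1,\dots,y_r$ and satisfies (1) and (2) of Theorem 4.1. The symmetric statement holds for $a>r$.

Let $\mathcal F_i$ be the family of maps $\varphi=\Psi_i^{-1}f^{-N_i}\Phi$, where $\Phi$ is a flat parametrization of a typical unstable manifold. Each $\varphi$ is defined on an open subset of $\mathbf C^p$, and the family is invariant under translations. The function $u^i_a\circ\varphi$ satisfies (1) and (2) if $a\le r$, and is pluriharmonic if $a>r$.

**Proposition 5.1.** *Let $K\subset\mathbb D$ be compact. For large $i$, the maps $\varphi\in\mathcal F_i$ with $\varphi(0)\in K$ are defined on a fixed ball. On it, they are uniformly $o(1)$-close to maps $\zeta\mapsto\varphi(0)+(R\zeta,0)$, with $R$ block-diagonal and unitary.*

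*Proof.* It suffices to prove this for the restrictions of $\varphi$ to each block $\mathbf C^{m_l}$. We do so for $l=r,r-1,\dots,1$. Assume the result for the blocks $a$ with $l<a\le r$.

• *The slower coordinates.* Let $l<a\le r$. Consider an open subset of $\mathbf C^{m_l}$ that $\varphi$ maps into a fixed compact subset of $\mathbb D$. On it, $\partial_{\zeta_a}(u_a^i\circ\varphi)$ is holomorphic, because $\zeta_a=0$. Since $u_a^i\circ\varphi-|\zeta_a|^2$ is pluriharmonic in $\zeta_a$, the induction hypothesis and Cauchy's estimates give
$$\partial_{\zeta_a}(u_a^i\circ\varphi)=\big((\partial_{y_a}u_a)\circ\varphi\big)\cdot\partial_{\zeta_a}(y_a\circ\varphi)+o(1).$$
The last factor is a holomorphic, almost unitary matrix, and $\partial_{y_a}u_a-\bar y_a$ is holomorphic. Therefore
$$\bar y_a\circ\varphi\ \text{ is uniformly $o(1)$-close to a holomorphic function on this set.}\tag{5.1}$$

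• *Equicontinuity.* Take $\varphi_i\in\mathcal F_i$, disks $\Delta_i$ in complex lines of $\mathbf C^{m_l}$ with radii tending to $0$, and points $\zeta^i\in\Delta_i$ with $\varphi_i(\zeta^i)\to P\in\mathbb D$. For a small $\delta$, let $D_i$ be the component of $\{|\varphi_i-P|<\delta\}\cap\Delta_i$ that contains $\zeta^i$. Push forward by $\varphi_i$ the harmonic measure of $D_i$ at $\zeta^i$, and let $\pi$ be a limit of these measures.

The $\pi$-mean of a pluriharmonic function is its value at $P$. The same holds for $u_a$ if $a\le l$ or $a>r$, because $u_a^i\circ\varphi_i$ is $o(1)$-close to a harmonic function on $D_i$. For $a=1$, property (2) gives $\int|y_1-P_1|^2d\pi=0$. Applying (2) again, we get $y_a=P_a$ on the support of $\pi$ for $a=2,\dots,l$, and in the same way for $a=s,\dots,r+1$. For $l<a\le r$ it follows from (5.1).

So $\pi$ is the Dirac mass at $P$. Hence $\varphi_i$ is $\delta$-close to $P$ on a subset of $\partial\Delta_i$ whose Poisson measure, seen from $\zeta^i$, tends to $1$.

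If the restrictions to $\mathbf C^{m_l}$ were not asymptotically equicontinuous at $0$, there would be points $\zeta^i\to0$ with $|\varphi_i(\zeta^i)-\varphi_i(0)|=3\delta$. Choose $\Delta_i$ centered at $0$ and containing $\zeta^i$, with radius tending to $0$ but much larger than $|\zeta^i|$. Apply the above to $0$ and to $\zeta^i$. We obtain two disjoint subsets of $\partial\Delta_i$ whose normalized lengths both tend to $1$, a contradiction.

• *The limits.* The restrictions are thus defined on a fixed ball and form a normal family. Let $\varphi$ be a limit. By (2), successively, $|y_a\circ\varphi|^2$ is pluriharmonic and $y_a\circ\varphi$ is constant, for $a<l$ and for $a>r$. By (5.1), $y_a\circ\varphi$ is also constant for $l<a\le r$. Finally $|y_l\circ\varphi|^2-|\zeta_l|^2$ is pluriharmonic, so $y_l\circ\varphi$ is an affine isometry. ∎

### 5.2. Plaques

Apply Proposition 5.1 to $f$ and to $f^{-1}$, fix a large $i$, and use $\Psi_i$ as a chart. Near $x_0$, typical unstable and stable manifolds contain graphs of a fixed size and of slope as small as we wish. We call their limits horizontal and vertical **plaques**.

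Plaques come with affine coordinates, with uniform bounds, and the properties (1)–(3) of Theorem 4.1 pass to them. We do not yet know that there is only one plaque of each type through a point.

**Corollary 5.2.** *The support of $\mu$ contains a neighborhood $U$ of $x_0$, and plaques of both types pass through every point of $U$.*

*Proof.* Near $x_0$, every point of the support lies on plaques of both types, and these are contained in the support. Starting from such a point, a horizontal move followed by a vertical one divides the distance to any given nearby point by at least $2$. The support is closed, so it contains that point. ∎

We shrink $U$ when needed, and put $X^\circ=\bigcup_kf^k(U)$. This invariant open set contains almost every stable and unstable manifold.

## 6. Holomorphic foliations and Hartogs extension

### 6.1. Intermediate foliations

Let $I=[i,j]$ with $i\le r+1$ and $j\ge r$. The **$I$-plaques** are the affine subspaces of direction $E_{[i,r]}$ in horizontal plaques, and those of direction $E_{[r+1,j]}$ in vertical plaques. If $i\le r<j$, we say that $I$ is mixed, and put $I'=[i+1,j]$ and $I''=[i,j-1]$.

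**Proposition 6.1.** *There is a continuous $f$-invariant foliation of $X^\circ$ by complex submanifolds, tangent almost everywhere to $E_I$, whose leaves contain the $I$-plaques through their points. If $I$ is mixed, then on each $I$-leaf the $I'$-leaves are locally the fibers of a holomorphic submersion $x$, and $S_i=|dx|^2$. Likewise the $I''$-leaves are the fibers of a holomorphic submersion $\tau$, and $S_j=|d\tau|^2$.*

*Proof.* We argue by descending induction from $I=[1,s]$. Suppose that the foliation exists in $U$ for a mixed interval $I$. Its leaves are locally the sets reached by convergent chains of $I$-plaques, so it is canonical and extends invariantly to $X^\circ$.

For $\alpha\in H_{\lambda_i}$, the potentials of $S_\alpha$ are uniformly smooth along $I$-plaques, by Theorem 4.1(3) and §2.2. By Lemma 8.1, they are uniformly $C^{3,1/2}$ along the $I$-leaves. So the restriction of $S_\alpha$ to these leaves is a continuous tensor on $X^\circ$, of class $C^1$ along them.

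By Lemma 2.1, the restriction of $S_i$ equals $Q_i$ almost everywhere. By Corollary 5.2, it is everywhere semi-positive of rank at most $m_i$. The plaques show that the rank is exactly $m_i$. Being closed, this form has an integrable kernel, and the leaves of the kernel contain the $I'$-plaques. These are the $I'$-leaves.

The obstruction to the holomorphy of the kernel is a continuous invariant tensor, with components in $\bar E_a^*\otimes E_b^*\otimes E_i$ for $a\in I$ and $b\in I'$. By Lemma 2.1, such a component vanishes unless $\chi_i=\chi_a+\chi_b$, which forces $a,b\le r$. In that case it vanishes by Theorem 4.1. So the kernel is holomorphic. The closed form $S_i$ is a transverse metric, and it is flat on plaques. This gives $x$; the argument for $\tau$ is symmetric. ∎

In particular plaques are unique, and so are the distributions $E_{[l,r]}$ on them. The splitting of a horizontal plaque is then recovered from Theorem 4.1(1): $E_r$ determines $d\zeta_r$, hence $E_{r-1}$, hence $d\zeta_{r-1}$, and so on. By compactness of the family of plaques, all $E_l$ and $Q_l$ extend continuously to $X^\circ$.

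### 6.2. A flat Kähler metric

Below, $u_l$ denotes a local potential of $S_l$ on $X$.

**Proposition 6.2.** *Each $I$-leaf has local holomorphic coordinates in which the $E_l$, $l\in I$, are coordinate subspaces and the $Q_l$ are constant. On it, every holomorphic section $Y$ of $E_l$ satisfies*
$$\bar\partial(Yu_l)=\iota_YQ_l.\tag{6.1}$$

*Proof.* We use ascending induction on $I$. If $I$ is not mixed, this is Theorem 4.1. Let $I=[i,j]$ be mixed, and let $M$ be a piece of an $I$-leaf. All the bounds below are locally uniform on $X^\circ$.

• *Smoothness.* Let $i<l<j$. The bundle $E_l$ is continuous, and holomorphic along the fibers of $x$ and of $\tau$. So it is holomorphic on $M$.

Let $Y$ be a holomorphic section of $E_l$. The continuous function $Yu_l$ satisfies (6.1) along both families of fibers. It is therefore uniformly smooth along each of these two holomorphic foliations, hence smooth on $M$. Thus (6.1) holds on $M$, and $Q_l$ is smooth. The forms $Q_i$ and $Q_j$ are smooth by Proposition 6.1. So all the bundles $E_l$ are smooth on $M$.

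• *The remaining obstruction.* Lift constant vector fields in $x$ and $\tau$ to sections $V$ of $E_i$ and $W$ of $E_j$. By induction, $V$ is holomorphic along the fibers of $\tau$, and $W$ along those of $x$. Differentiating their coefficients in holomorphic coordinates, put
$$Z=\bar V(W),\qquad Z'=\bar W(V),\qquad\text{so that}\quad[V,\bar W]=\bar Z-Z'.$$
The vectors $Z$ and $Z'$ lie in $E_{[i+1,j-1]}$ and define continuous invariant tensors. By Lemma 2.1, they can only have a component in the space $E_l$ with $\chi_l=\chi_i+\chi_j$. We show that it vanishes. Replacing $f$ by $f^{-1}$ if necessary, assume $l\le r$.

On $M$, the current $D=S_l-Q_l$ is annihilated by $\iota_Y$ and $\iota_{\bar Y}$ for $Y\in E_l$, by (6.1). Cartan's formula gives $\mathcal L_YD=-\iota_Y\,dQ_l$, and similarly for $\bar Y$. By induction, the brackets of $Y$ and $\bar Y$ with $V$ and $\bar W$ lie in $E_l\oplus\bar E_l$. Evaluating on $(V,\bar W)$, we find that the distribution $\Xi=S_l(V,\bar W)$ satisfies
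$$Y\Xi=\pm Q_l(Y,\bar Z),\qquad\bar Y\Xi=\pm Q_l(Z',\bar Y).\tag{6.2}$$
Write $S_l=\tilde\alpha_l+dd^cv$. Then
$$\Xi=\tilde\alpha_l(V,\bar W)+V(\bar Wv)-\bar Zv.\tag{6.3}$$
The functions $\bar Wv$ and $\bar Zv$ are continuous. The identities (6.2) and (6.3) differentiate them only in unstable directions, so they hold on each $[i,r]$-leaf.

• *Averaging.* Along the $[i,r]$-leaves, transport $E_i$ and $E_l$ by the affine structure, and $E_j$ by the holonomy of the fibers of $\tau$. These connections are flat, unitary and $f$-invariant. Translations along $E_i\oplus E_l$ thus act on the bundle of orthonormal frames of $E_i\oplus E_l\oplus E_j$, and preserve its natural probability measure.

The covariant derivatives of $Z$ and $Z'$ in these directions have non-zero exponent, so they vanish. Hence $Z$ and $Z'$ are invariant under the action. We may restrict to an invariant set on which they are bounded.

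By Theorem 4.1, $\tilde\alpha_l(V,\bar W)$ is integrable. The function $v$ is bounded, and its Laplacians along $E_j$ and along $E_l$ are integrable. Averaging the Laplacian of $v^2$ along these directions shows that $\bar Wv$ and $\bar Zv$ are square-integrable.

By (6.3), a mollification of $\Xi$ along the action is therefore integrable, and so are its derivatives. These derivatives have zero conditional expectation with respect to the invariant sets. By (6.2), $Z=Z'=0$ almost everywhere, hence everywhere.

• *Conclusion.* All the bundles $E_l$ are now holomorphic on $M$, and (6.1) holds for $l=i,j$ by Proposition 6.1. So $\iota_YQ_l$ is $\bar\partial$-closed for every holomorphic vector field $Y$. This means that $Q_l$ is closed. The Kähler metric $\sum_{l\in I}Q_l$ is thus locally a product, and its factors are flat by Theorem 4.1. ∎

For $I=[1,s]$, we obtain a flat Kähler metric $Q=\sum Q_l$ on $X^\circ$, for which $f$ is affine. In flat coordinates, the density of $\mu$ is constant along both the stable and the unstable foliation. So it is locally constant, and positive by Corollary 5.2. Each component of $X^\circ$ therefore has finite $Q$-volume.

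### 6.3. Hartogs extension

Fix a generic point, and let $b\in\mathbf C^q\mapsto\Phi(0,b)$ be a flat parametrization of its stable manifold. Transport a frame of the unstable bundle parallelly along it. Let $\Phi(a,b)$ be the point reached from $\Phi(0,b)$ by the geodesic with unstable velocity $a\in\mathbf C^p$, whenever this geodesic is defined in $X^\circ$.

The domain $\mathcal U$ of $\Phi$ is open and connected, and $\Phi$ is a holomorphic local isometry. Moreover, $\mathcal U$ contains $\{0\}\times\mathbf C^q$, and it contains $\mathbf C^p\times\{b\}$ for almost every $b$.

Expand a holomorphic function on $\mathcal U$ in powers of $a$. Its radius of convergence is infinite for almost every $b$. By Hartogs' lemma on plurisubharmonic functions, the series converges locally uniformly on $\mathbf C^n$. So the envelope of holomorphy of $\mathcal U$ is $\mathbf C^n$.

By a theorem of Ivashkovich [Iv], a meromorphic map from a domain of $\mathbf C^n$ to a compact Kähler manifold extends meromorphically to the envelope of holomorphy. We obtain a meromorphic map $\Phi\colon\mathbf C^n\dashrightarrow X$.

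### 6.4. Proof of the main theorem

Let $\Gamma$ be the group of holomorphic isometries $\gamma$ of $\mathbf C^n$ such that $\Phi\circ\gamma=\Phi$. It is discrete, because $\Phi$ is locally injective on $\mathcal U$. By analytic continuation, two points of $\mathcal U$ with the same image lie in the same $\Gamma$-orbit.

Since $\mathcal U$ has full measure and $\Phi(\mathcal U)$ has finite volume, $\Gamma$ has finite covolume. By Bieberbach's theorems [Wo], its translations form a lattice $\Lambda$ of finite index. Put $T=\mathbf C^n/\Lambda$ and $G=\Gamma/\Lambda$. The induced map $T/G\dashrightarrow X$ is dominant, and injective on an open set of full measure. So it is bimeromorphic.

In particular $\Phi(\mathcal U)$ has full measure. Thus $f$ lifts locally to an affine map $F$, and $f\circ\Phi=\Phi\circ F$ everywhere. For $\gamma\in\Gamma$, the map $F\gamma F^{-1}$ preserves $\Phi$, so it is an isometry. Hence $F$ normalizes $\Gamma$, and acts on $T$.

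It remains to show that $X\dashrightarrow T/G$ is holomorphic. Take a projective modification $\pi_1\colon Y\to X$ on which it becomes a morphism $\pi_2$. The flat form of $T/G$ is a sum $\kappa=\kappa^u+\kappa^s$ of its unstable and stable parts, which are positive and have continuous potentials. Put $Q^{u}=(\pi_1)_*\pi_2^*\kappa^{u}$, and define $Q^s$ likewise.

We have $(f^{-k})^*Q^u\le\varepsilon_kQ^u$ with $\varepsilon_k\to0$. The largest Lelong number of a closed positive current is finite, and is preserved by automorphisms. So $Q^u$ has no positive Lelong number, and neither has $Q^s$. The same is then true of $\pi_1^*(Q^u+Q^s)$ by [Fa].

This last current differs from $\pi_2^*\kappa$ by an exceptional divisor, which must therefore vanish. So $\pi_2^*\kappa$ has degree zero on every curve contracted by $\pi_1$. The fibers of $\pi_1$ being connected and projective, $\pi_2$ factors through $X$. Thus $(X,f)$ is a Kummer example.

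Conversely, let $(X,f)$ be a Kummer example. The maps $f$ and $F$ have the same dynamical degrees [DN], hence the same topological entropy. The Haar measure has maximal entropy for $F$. Its image on $X$ is an absolutely continuous invariant measure with the same entropy, so it equals $\mu_f$. ∎

## 7. Consequences and applications

### 7.1. Proof of Corollary 1.2

The main theorem gives (1)⇔(4), and Lebesgue's differentiation theorem gives (1)⇒(3). If (3) holds, the results of [LY, II] show that all the partial dimensions of $\mu_f$ are maximal, and the entropy formula there gives (2). Finally, a hyperbolic measure that satisfies Pesin's formula for both $f$ and $f^{-1}$ is absolutely continuous [Le, Corollaire 5.6]. So (2)⇒(1). ∎

### 7.2. Proof of Corollary 1.3

The canonical volume is $f$-invariant. If its entropy is maximal, it equals $\mu_f$ by uniqueness, and the main theorem applies. ∎

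### 7.3. Proof of Corollary 1.4

For a Kummer example, $d_1$ is an eigenvalue of $F^*$ on the lattice $H^2(T;\mathbf Z)$, which has rank $n(2n-1)$. ∎

## 8. Appendix

The following variant of Journé's lemma [Jo] does not require the plaques to form foliations.

**Lemma 8.1.** *For all $a,b$ there is $\varepsilon_0>0$ with the following property. Let $u$ be a continuous function on an open subset of $\mathbf R^a\times\mathbf R^b$. Assume that through every point there pass a graph over a ball of $\mathbf R^a$ and a graph over a ball of $\mathbf R^b$, of a fixed radius and of slope at most $\varepsilon_0$. Assume that these graphs, and the restrictions of $u$ to them, are uniformly bounded in $C^4$. Then $u$ is locally $C^{3,1/2}$, with uniform bounds.*

*Proof.* Consider functions $w_k$, continuous and bounded by $1$ on the unit ball, with such graphs crossing the ball. Assume that the slopes, and the fourth derivatives of $w_k$ along the graphs, tend to $0$.

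By interpolation, the first derivatives along the graphs are locally bounded. Two nearby points are joined by a convergent chain of graphs whose length is comparable to their distance. So the $w_k$ are locally uniformly Lipschitz. Every limit is polynomial of degree at most $3$ in each factor, hence a polynomial with bounded coefficients.

It follows that there are $\theta\in(0,\frac12)$, $\varepsilon_0$ and $C_0$ with the following property. If $|w|\le1$, and the slopes and the fourth derivatives are at most $\varepsilon_0$, then $|w-P|\le\theta^{7/2}$ on the ball of radius $\theta$, for some polynomial $P$ of degree at most $3$ with coefficients at most $C_0$.

Zoom in at a point and normalize $u$, so that $|u|\le1$ and so that the fourth derivatives of $u$ along the graphs, and the derivatives of order $2$ to $4$ of the graphs, are very small. Apply the above successively to
$$w(x)=\theta^{-7k/2}(u-P_k)(\theta^kx),$$
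where $P_k$ is the polynomial produced by the first $k$ steps. The $P_k$ have bounded coefficients, so the fourth derivatives of $w$ along the rescaled graphs are at most $\theta^{k/2}\varepsilon_0$. The iteration therefore continues indefinitely. At every point, $u$ is approximated at every scale $t$ by a cubic polynomial with error $O(t^{7/2})$. This is Campanato's characterization of $C^{3,1/2}$. ∎

## References

[BP] L. Barreira, Ya. Pesin, *Nonuniform hyperbolicity*, Cambridge Univ. Press, 2007.

[BG] C. Benson, C. Gordon, Kähler and symplectic structures on nilmanifolds, *Topology* 27 (1988).

[BD] F. Berteloot, C. Dupont, Une caractérisation des endomorphismes de Lattès par leur mesure de Green, *Comment. Math. Helv.* 80 (2005).

[BL] F. Berteloot, J.-J. Loeb, Une caractérisation géométrique des exemples de Lattès de $\mathbb P^k$, *Bull. Soc. Math. France* 129 (2001).

[CD] S. Cantat, C. Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, *J. Eur. Math. Soc.* 22 (2020).

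[dT] H. De Thélin, Sur les exposants de Lyapounov des applications méromorphes, *Invent. Math.* 172 (2008).

[dTD] H. De Thélin, T.-C. Dinh, Dynamics of automorphisms on compact Kähler manifolds, *Adv. Math.* 229 (2012).

[DN] T.-C. Dinh, V.-A. Nguyên, Comparison of dynamical degrees for semi-conjugate meromorphic maps, *Comment. Math. Helv.* 86 (2011).

[DS] T.-C. Dinh, N. Sibony, Super-potentials for currents on compact Kähler manifolds and dynamics of automorphisms, *J. Algebraic Geom.* 19 (2010).

[Fa] C. Favre, Note on pull-back and Lelong number of currents, *Bull. Soc. Math. France* 127 (1999).

[FT] S. Filip, V. Tosatti, Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics, *Amer. J. Math.* 143 (2021).

[Iv] S. Ivashkovich, The Hartogs-type extension theorem for meromorphic maps into compact Kähler manifolds, *Invent. Math.* 109 (1992).

[Ja] S. Jang, Kummer rigidity for hyperkähler automorphisms, arXiv:2109.06722.

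[JV] M. Jonsson, D. Varolin, Stable manifolds of holomorphic diffeomorphisms, *Invent. Math.* 149 (2002).

[Jo] J.-L. Journé, A regularity lemma for functions of several variables, *Rev. Mat. Iberoamericana* 4 (1988).

[KS] B. Kalinin, V. Sadovskaya, Normal forms for non-uniform contractions, *J. Mod. Dyn.* 11 (2017).

[Ka] A. Katok, Entropy and closed geodesics, *Ergodic Theory Dynam. Systems* 2 (1982).

[Ko] J. Komlós, A generalization of a problem of Steinhaus, *Acta Math. Acad. Sci. Hungar.* 18 (1967).

[Le] F. Ledrappier, Propriétés ergodiques des mesures de Sinaï, *Publ. Math. IHÉS* 59 (1984).

[LY] F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, II, *Ann. of Math.* 122 (1985).

[OT] K. Oguiso, T. T. Truong, Explicit examples of rational and Calabi–Yau threefolds with primitive automorphisms of positive entropy, *J. Math. Sci. Univ. Tokyo* 22 (2015).

[OA] OpenAI, Entropy equality and local symmetry in negative curvature, preprint, 2026.

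[Wo] J. Wolf, *Spaces of constant curvature*, McGraw-Hill, 1967.

[Ya] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).

[Zd] A. Zdunik, Parabolic orbifolds and the dimension of the maximal measure for rational maps, *Invent. Math.* 99 (1990).

[Zh] J. Zhang, Codimension-one holomorphic Anosov diffeomorphisms, arXiv:2609.37695.
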